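# Global magnetic confinement for the three-dimensional relativistic Vlasov–Maxwell system with one symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence, uniqueness and magnetic confinement for large smooth solutions of the three-dimensional multi-species relativistic Vlasov–Maxwell system with axial, helical or translational symmetry. This includes the tokamak geometry: a solid torus of arbitrary cross-section. For a monotone magnetic wall, confinement holds for all such data if and only if the external flux function diverges at the boundary. No rate of divergence is needed.

## 1. Introduction

### Known results

Nguyen, Nguyen and Strauss [NNS] proved that the 1.5-dimensional relativistic Vlasov–Maxwell system in an interval has global classical solutions that never reach the boundary. They assume that the external magnetic potential blows up at least like a negative power of the distance to the boundary. Zhang [Z] studied the limit of this model to specular reflection.

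Jang, Strain and Wong [JSW] proved the analogous theorem for rotationally symmetric planar plasmas in an annulus. They allow any blow-up rate and time-dependent finite truncations of the potential, and they name three-dimensional toroidal geometry as the goal.

In these works the unknowns depend on a single space variable. The other confinement results we know concern steady states, such as [We], or electrostatic models, such as [CCM].

Without a confining field, global regularity was obtained for translation-invariant data by Glassey and Schaeffer [GSc], for axisymmetric data by Wang [Wa], and for general one-species data in the recent preprint [O]. These results do not cover a singular external field, and we do not use them.

### Setting

Consider finitely many species with masses $m_\alpha>0$ and charges $q_\alpha\ne0$. Put $\kappa_\alpha=q_\alpha/m_\alpha$, and for $v\in\mathbb R^3$ put $\gamma=\sqrt{1+|v|^2}$ and $\hat v=v/\gamma$. The system is

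$$
\begin{gathered}
\partial_tf_\alpha+\hat v\cdot\nabla_xf_\alpha+F_\alpha\cdot\nabla_vf_\alpha=0,\qquad
F_\alpha=\kappa_\alpha\big(E+\hat v\times(B+B_{\rm ext})\big),\\
\partial_tE=\operatorname{curl}B-j,\qquad \partial_tB=-\operatorname{curl}E,\qquad
(\rho,j)=\sum_\alpha q_\alpha\int(1,\hat v)f_\alpha\,dv .
\end{gathered}\tag{1}
$$

The particles live in an open set $\Omega\subset\mathbb R^3$, and $f_\alpha$ is extended by zero. Maxwell's equations hold in $\mathbb R^3$. In one dimension this corresponds to prescribing the incoming waves at the endpoints.

The functions $\operatorname{div}E-\rho$ and $\operatorname{div}B$ are independent of time. Gauss's laws therefore persist if they hold initially, but we do not need to assume them.

Let $Z$ be one of the Killing fields

$$
(0,0,1),\qquad(-x_2,x_1,0),\qquad(-x_2,x_1,\ell)\quad(\ell\neq0).
$$

Then $Z(x)=Z(0)+Mx$ with $M$ antisymmetric. Let $\mathfrak g_\sigma$ be the flow of $Z$. *Invariant* means invariant under this flow. For example, $f(\mathfrak g_\sigma x,e^{\sigma M}v)=f(x,v)$ and $E(\mathfrak g_\sigma x)=e^{\sigma M}E(x)$.

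We assume that $\Omega$ is invariant, that $Z\ne0$ on $\overline\Omega$, and that

$$
B_{\rm ext}=\frac{\nabla\psi\times Z}{|Z|^2}+B_0 .
$$

Here $\psi$ and $B_0$ are time-independent, smooth and invariant in $\Omega$, and $B_0$ is bounded on bounded sets. For rotations, $\psi$ is the poloidal flux function and $B_0$ may be the toroidal field. We impose one of two structural conditions.

**(H1) Monotone wall.** Each point of $\partial\Omega$ has a neighbourhood $U$ with a smooth function $d$ such that $\nabla d\neq0$, $Z\cdot\nabla d=0$ and $\Omega\cap U=\{d>0\}$. On $\Omega\cap U$ we have $\psi=\Psi(d)$, where $\Psi$ is smooth and monotone on an interval $(0,d_0)$.

**(H2) Gradient bound.** For some $a<3$, the function $|\nabla\psi|/(1+|\psi|)^a$ is bounded on bounded subsets of $\Omega$.

The confinement condition is

$$
|\psi(x)|\to\infty\quad\text{as $x$ tends to any point of }\partial\Omega. \tag{C}
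$$

In a smooth domain, (H1) and (C) hold if $\psi=\Psi(\operatorname{dist}(x,\partial\Omega))$ near the boundary, with $\Psi(d)=d^{-k}$ for any $k>0$, or $\log\log(1/d)$, or $e^{1/d}$. Condition (H2) requires neither monotonicity nor boundary regularity.

A solution is *admissible* if each $f_\alpha\geq0$ and, for all $L$ and all $T$ in the interval of existence, $\operatorname{supp}f_\alpha\cap\{t\le T,\ |x|\le L\}$ is a compact subset of $[0,T]\times\Omega\times\mathbb R^3$. Admissible data are defined in the same way. For bounded $\Omega$, admissibility says that on each finite time interval the momenta are bounded and the plasma keeps a positive distance from the wall.

### New results

**Theorem 1.** *Assume (C) and either (H1) or (H2). Every $C^\infty$ invariant admissible datum $(f^0_\alpha,E^0,B^0)$ launches a global $C^\infty$ invariant admissible solution of (1). It is unique among admissible $C^1$ solutions.*

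**Theorem 2.** *Assume (H1). If (C) fails, there are $C^\infty$ invariant admissible data, satisfying both Gauss laws, that have no global admissible $C^1$ solution.*

**Corollary 3.** *Let $Z$ be the rotation field, and let $\overline\Omega\subset\mathcal U$, where $\mathcal U$ is a smooth bounded invariant domain. Theorem 1 remains true with Maxwell's equations posed in $\mathcal U$ under the perfect conductor condition $E\times\mathbf n=0$. Here the field data are smooth on $\overline{\mathcal U}$ and satisfy the compatibility conditions of all orders.*

The slab field of [NNS] and the reference field of [JSW] have the form above. Those papers also require a second symmetry and planar momenta. Theorem 1 removes both requirements and allows arbitrary cross-sections.

Unlike the one-dimensional theory, we use smooth data, assume (H1) or (H2), and let radiation cross $\partial\Omega$. As in [NNS], the distance to the wall may depend on the time interval.

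### Method

In one space variable the fields are bounded by conserved quantities, whatever $B_{\rm ext}$ is. In higher dimensions one must control the radiation of the particles turned by the wall. A particle of energy $P$ can penetrate to $|\psi|\approx P$. For $\psi=d^{-k}$ it meets a field of size $P^{1+1/k}$ there, so a direct Gronwall argument fails.

We instead bound the total force exerted by the wall through two virial identities (Section 5). We then combine this with a field representation adapted to the symmetry (Section 6) and an averaging estimate along its orbits (Section 7). Under (H1), the work done on any particle is then $O(P^{2/3}\log^5P)$, where $P$ is the largest energy.

Several ideas come from earlier work. The representation modifies that of Glassey and Strauss [GSt]. Bounding the symmetric component of the vector potential follows [GSc], and using canonical momentum for confinement follows [NNS]. The change of variables along a trajectory and the use of transversality of radiation are due to Pallard [P1, P2]. A similar dyadic decomposition appears in [O].

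## 2. Local theory

Put

$$
\mathcal E=\tfrac12(|E|^2+|B|^2)+\sum m_\alpha\int\gamma f_\alpha\,dv,\qquad
\mathcal S=E\times B+\sum m_\alpha\int vf_\alpha\,dv .
$$

The energy and momentum identities are

$$
\partial_t\mathcal E+\operatorname{div}\mathcal S=0,\qquad|\mathcal S|\le\mathcal E, \tag{2}
$$

$$
\partial_t\mathcal S+\operatorname{div}\mathcal T=j\times B_{\rm ext}-(\operatorname{div}E-\rho)E-(\operatorname{div}B)B. \tag{3}
$$

Here $\mathcal T$ is the stress tensor of the particles and of $(E,B)$, and $|\mathcal T|\le C\mathcal E$. By (2), the energy in a ball of radius $L$ at time $t$ is at most the initial energy in the concentric ball of radius $L+t$. The characteristic flow preserves phase volume, and $\|f_\alpha\|_\infty$ is conserved. Finally,

$$
\Box E=-\nabla\rho-\partial_tj-\nabla(\operatorname{div}E-\rho),\qquad
\Box B=\operatorname{curl}j-\nabla\operatorname{div}B, \tag{4}
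$$

and the last term in each equation is fixed by the data.

**Uniqueness.** The difference of two admissible $C^1$ solutions satisfies

$$
(\partial_t+\hat v\cdot\nabla_x+F\cdot\nabla_v)\delta f=-\kappa(\delta E+\hat v\times\delta B)\cdot\nabla_v\tilde f .
$$

Momenta are bounded in the cone $|x|+t\le L$, so $\|\delta j\|_2\le C\|\delta f\|_2$ on its time slices. The $L^2$ energy estimate shows that the solutions agree in the cone if their data agree on its base. In particular, invariance propagates.

**A reduction.** Put $r(x)=|x|$ for rotations and $r(x)=(x_1^2+x_2^2)^{1/2}$ otherwise. Each set $\{r\le L\}$ is the union of the orbits through a compact set. Multiplying $f^0_\alpha$ by a cutoff in $r$ and using uniqueness in cones, we reduce Theorem 1 to the case where $f_\alpha^0$ is supported in some $\{r\le L_0\}$. We assume this from now on.

**Proposition 4.** *There is a maximal smooth invariant admissible solution on an interval $[0,T)$. Under (C), if $T<\infty$, then $\gamma+|\psi|$ is unbounded on the supports of the $f_\alpha$.*

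*Proof.* By (C), each set $\{x\in\Omega:r\le L,\ |\psi|\le C\}$ is the union of the orbits through a compact subset of $\Omega$. We can multiply $B_{\rm ext}$ by an invariant cutoff equal to one near such a set. Since speeds are below one, it suffices to treat a field $B_{\rm ext}$ that is smooth on $\mathbb R^3$. We must show that the solution then exists locally and continues while the momenta are bounded.

Subtract from $K=(E,B)$ the smooth solution of Maxwell's evolution equations with $j=0$ and the same data. The remainder is supported in $\{r\le L_0+t\}$. In the non-rotational cases everything is periodic in $x_3$, and we work on the quotient, where this set is compact.

The usual Sobolev theory now applies (cf. [Wo]). The iteration is bounded in $H^k$, $k\ge5$, and contracts in $L^2$. By Moser's commutator estimate, the solution continues smoothly while the momenta, $K$, $\nabla K$ and $\nabla_{x,v}f$ are bounded. We recall the argument of [GSt] that bounded momenta imply the other bounds. Supremum norms are over $\{r\le L_0+T\}$.

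Let $k_i(z,v)$ denote any kernel that is smooth for $z\ne0$ and homogeneous of degree $-i$ in $z$. Put $\omega=z/|z|$, $\mathcal D=\partial_t+\hat v\cdot\nabla_x$, $[g]=g(t-|z|,x+z,v)$ and

$$
\mathcal I(k,g)=\int_{|z|\le t}\int k\,[g]\,dv\,dz .
$$

The chain rule gives

$$
[\partial_tg]=\frac{[\mathcal Dg]-\hat v\cdot\nabla_z[g]}{1+\hat v\cdot\omega},\qquad
[\nabla_xg]=\nabla_z[g]+\omega[\partial_tg]. \tag{5}
$$

For any space-time derivative $\partial$, integration by parts therefore gives

$$
\mathcal I(k_1,\partial g)=\mathcal I(k_2,g)+\mathcal I(k_1,\mathcal Dg),
$$

up to a smooth function determined by $g(0)$. Use (4) and $\mathcal Df=-\operatorname{div}_v(Ff)$. Up to such a function, $K$ is a sum of terms $\mathcal I(k_2,f)$ and $\mathcal I(k_1,Ff)$. Gronwall's inequality bounds $K$.

Now differentiate in $x$. Since $\mathcal D(Ff)=(\mathcal DF)f-F\operatorname{div}_v(Ff)$, the same identity and an integration by parts in $v$ give

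$$
|\mathcal I(k_1,\partial(Ff))|\le C+C\int_0^t\|\nabla K\|_\infty .
$$

Let $N(t)=2+\sup_{s\le t}\|\nabla_{x,v}f(s)\|_\infty$. In $\mathcal I(k_2,\partial f)$, the region $|z|<1/N(t)$ contributes $O(1)$. By (5) and integration by parts, the rest contributes $O(\log N(t))$. The differentiated Vlasov equation gives $\log N(t)\le C+C\int_0^t\|\nabla K\|_\infty$. Gronwall's inequality now bounds $\nabla K$ and $N$. ∎

## 3. Setup for the a priori estimate

In Sections 3–8 we assume the hypotheses of Theorem 1 and suppose that $T<\infty$. We will bound $\gamma+|\psi|$ on the supports.

Let $Q=\overline\Omega\cap\{r\le L_0+T\}$. This set contains all particles. Let $Q'$ be its closed $\tau$-neighbourhood, where $0<\tau<\min(1,T)$ is so small that the following hold.

* **(a)** On $Q'$ we have $c\le|Z|\le C$, with $c>0$ and $|M|\tau\le c/4$.
* **(b)** A ball of radius $\varrho\le\tau$ centred in $Q$ meets each orbit in at most one arc, of $\sigma$-length at most $C\varrho$.
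* **(c)** Under (H1), if $x\in Q$ and $\operatorname{dist}(x,\partial\Omega)\le2\tau$, there is a unit vector $\nu_x\perp Z(x)$ with this property: each line parallel to $\nu_x$ meets $\Omega\cap\{|y-x|\le\tau\}$ in an interval, on which $\psi$ is monotone and $|\nabla\psi|\le2|\nu_x\cdot\nabla\psi|$.

These follow from compactness modulo the symmetry. For (b), the relevant orbits are lines, circles of radius bounded below, or helices of fixed pitch and bounded radius. For (c), take $\nu_x=\nabla d(x)/|\nabla d(x)|$.

Shift time so that $T-\tau$ becomes $0$. Fix $t_*<\tau$ and put

$$
P=2+\sup\{\gamma:\ (t,x,v)\in\operatorname{supp}f_\alpha\text{ for some }\alpha,\ 0\le t\le t_*\}.
$$

All times below lie in $[0,t_*]$. **Constants in $\lesssim$ and $O(\cdot)$ may depend on $\tau$, on the geometry, on $B_{\rm ext}$ and on the smooth data at the new time $0$. They do not depend on $t_*$ or $P$.** For a dyadic number $A$, the notation $x\sim A$ means $A\le x<2A$.

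**Orbit coordinates.** Let $\Pi=\{x_2=0,\ x_1>0\}$ for rotations and $\Pi=\{x_3=0\}$ otherwise. In the coordinates $y=\mathfrak g_\sigma z$, $z\in\Pi$, we have $dy=d\sigma\,d\mu(z)$, where $\mu$ has a smooth positive density. For invariant $h(s,y)\ge0$ put

$$
\|h\|=\int_0^{t_*}\!\!\int_{\Pi\cap Q'}h\,d\mu\,ds .
$$

This is the integral of $h$ over $[0,t_*]$ times a fixed compact set. The local energy bound and (b) give

$$
\|1+\mathcal E\|\lesssim1,\qquad\int_{|y-x|\le\varrho}\mathcal E(s,y)\,dy\lesssim\varrho\qquad(x\in Q,\ \varrho\le\tau). \tag{6}
$$

**Light cones.** Given $(t,x)$ with $x\in Q$, write

$$
R=|y-x|,\qquad\omega=\frac{y-x}R,\qquad e=\frac{Z(y)}{|Z(y)|},\qquad\beta=|\omega\cdot e| .
$$

Cone integrals are over $R\le t$, and their integrands are evaluated at time $s=t-R$. Since $M$ is antisymmetric,

$$
\omega\cdot Z(y)=\omega\cdot Z(x). \tag{7}
$$

In particular, $\beta$ is comparable to $|\omega\cdot Z(x)|$. Integrating (2) over the solid backward cone of height $\min(\varrho,t)$ and using (6), we get

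$$
\int_{R\le\varrho}\int\gamma(1+\hat v\cdot\omega)f_\alpha\,dv\,dy\lesssim\varrho . \tag{8}
$$

Define the invariant potentials

$$
(A_0,A)(t,x)=\frac1{4\pi}\int_{R\le t}(\rho,j)\,\frac{dy}R,
$$

and write

$$
E=-\nabla A_0-\partial_tA+E^\flat,\qquad B=\operatorname{curl}A+B^\flat . \tag{9}
$$

By (4), $E^\flat$ and $B^\flat$ solve wave equations with smooth data and fixed smooth sources. They are invariant, so they are $O(1)$ on $Q'$.

**A volume bound.** Fix $y$ and $\omega$, and let $\Theta\lesssim1$. For any interval $I$,

$$
\big|\{v:\ \gamma\le2\Gamma,\ |\hat v+\omega|\lesssim\Theta,\ e\cdot v\in I\}\big|\lesssim|I|\,\Gamma^2\Theta\min(1,\Theta/\beta). \tag{10}
$$

Indeed, the set lies in a cylinder with axis $\omega$, length $4\Gamma$ and radius $C\Gamma\Theta$. Every plane section of this cylinder has area $\lesssim\Gamma^2\Theta$. A section normal to $e$ also has area $\lesssim(\Gamma\Theta)^2/\beta$, as one sees by projecting along $\omega$.

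## 4. The canonical momentum is bounded

Write the singular part of the force as

$$
F^w_\alpha=\kappa_\alpha\,\hat v\times\frac{\nabla\psi\times Z}{|Z|^2}
=\kappa_\alpha\frac{(\hat v\cdot Z)\nabla\psi-(\hat v\cdot\nabla\psi)Z}{|Z|^2}. \tag{11}
$$

With $H=1+|E|+|B|$, we have $|F_\alpha-F_\alpha^w|\lesssim H$ and $H^2\lesssim1+\mathcal E$.

**Lemma 5.** *On the support of $f_\alpha$ we have $|Z\cdot v+\kappa_\alpha\psi|\lesssim1$.*

*Proof.* Invariance gives $Z\cdot\nabla A_0=0$ and $(Z\cdot\nabla)A=MA$. The second identity implies $Z\cdot(\hat v\times\operatorname{curl}A)=-\hat v\cdot\nabla(Z\cdot A)$. Also $v\cdot M\hat v=0$. Hence, along characteristics,

$$
\frac d{dt}\big(Z\cdot v+\kappa_\alpha\psi+\kappa_\alpha Z\cdot A\big)
=\kappa_\alpha Z\cdot\big(E^\flat+\hat v\times(B^\flat+B_0)\big)=O(1).
$$

Let $A_*=1+\sup_{[0,t_*]\times Q}|Z\cdot A|$, which is finite. Then $|Z\cdot v+\kappa_\alpha\psi|\lesssim A_*$ on the support. It remains to bound $A_*$.

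By (7) and $\operatorname{div}(\rho Z)=0$, the integral of $\rho(s,y)\,Z(x)\cdot\omega$ over each sphere centred at $x$ vanishes. Therefore

$$
4\pi Z(x)\cdot A(t,x)=\sum q_\alpha\iint Z(x)\cdot(\hat v+\omega)f_\alpha\,\frac{dv\,dy}R .
$$

Split this integral into dyadic regions $R\sim\varrho$, $\gamma\sim\Gamma$, $(1+\hat v\cdot\omega)^{1/2}\sim\Theta$. Since

$$
2(1+\hat v\cdot\omega)=\gamma^{-2}+|\hat v+\omega|^2,
$$

we have $|\hat v+\omega|\lesssim\Theta$ and $\Gamma\Theta\gtrsim1$ in each region.

By (8), a region contributes $\lesssim(\Gamma\Theta)^{-1}$. By (10), it also contributes

$$
\lesssim\frac\Theta\varrho\int_{R\sim\varrho}A_*\Gamma^2\Theta^{3/2}\beta^{-1/2}\,dy
\lesssim A_*\varrho^2(\Gamma\Theta)^2\Theta^{1/2}.
$$

The geometric mean of these bounds, with weights $3/4$ and $1/4$, is

$$
A_*^{1/4}\varrho^{1/2}(\Gamma\Theta)^{-1/4}\Theta^{1/8}.
$$

This is summable over dyadic $\Gamma\gtrsim1/\Theta$, $\Theta\lesssim1$ and $\varrho\le1$. Thus $A_*\lesssim A_*^{1/4}$, and so $A_*\lesssim1$. ∎

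## 5. The force exerted by the wall

Write $\langle\psi\rangle=1+|\psi|$.

**Lemma 6.** *Under (H1), for every $J\ge1$,*

$$
\Big\|\mathbf 1_{\langle\psi\rangle\le2J}\int|F^w_\alpha|f_\alpha\,dv\Big\|\lesssim J .
$$

*Proof.* Away from $\partial\Omega$ the force $F_\alpha^w$ is bounded and (6) applies. By compactness, it suffices to bound the space-time integral near one boundary point.

Take $U,d,\Psi$ from (H1) and put $\nu=\nabla d$. By (C) and Lemma 5, we may shrink $U$ so that:

* $U$ is bounded, $|\nu|$ is comparable to $1$, and $\nabla\nu$ is bounded;
* $\psi$ has a fixed sign on $U\cap\Omega$, and $|\Psi|$ is nonincreasing;
* on $\operatorname{supp}f_\alpha$ over $U$, we have $|Z\cdot v|\ge1$, and $Z\cdot v$ has the sign of $-\kappa_\alpha\psi$.

Since $Z\cdot\nu=0$, formula (11) shows that the wall pushes every species inward. On the support over $U$,

$$
F_\alpha^w\cdot\nu=|\kappa_\alpha|\,|\hat v\cdot Z|\,|\nabla\psi|\,|\nu|/|Z|^2\ge0. \tag{12}
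$$

Fix $0\le\eta\in C_c^\infty(U)$, equal to one near the boundary point. Test (3) against $\eta\nu$, and note that

$$
j\times B_{\rm ext}=\sum m_\alpha\int F^w_\alpha f_\alpha\,dv+j\times B_0 .
$$

All terms other than those containing $F^w_\alpha$ are controlled by the local energy. By (12),

$$
\iiint\eta\,|\hat v\cdot Z|\,|\nabla\psi|\,f_\alpha\,dv\,dx\,dt\lesssim1. \tag{13}
$$

This controls the first term of (11). It also controls the second term where $|v\cdot\nu|\le1$, because there

$$
|\hat v\cdot\nabla\psi|\lesssim|\nabla\psi|/\gamma\le|\hat v\cdot Z|\,|\nabla\psi| .
$$

For the remaining part, let $\chi$ be smooth, odd and nondecreasing, with $\chi=1$ on $[1,\infty)$. Use the bounded multiplier

$$
W=\eta\,e^{-|\psi|/J}\chi(v\cdot\nu).
$$

Apply $\hat v\cdot\nabla_x+F_\alpha\cdot\nabla_v$ to $W$. The derivative of the exponential gives

$$
J^{-1}\eta\, e^{-|\psi|/J}|\Psi'|\,(\hat v\cdot\nu)\,\chi(v\cdot\nu)\ge0 .
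$$

The term $F^w_\alpha\cdot\nabla_vW$ is nonnegative by (12). Derivatives of $\eta$ and $\nu$ give $O(\gamma)$. So, on the support over $U$, and with a constant $c'>0$,

$$
(\hat v\cdot\nabla_x+F_\alpha\cdot\nabla_v)W\ge
\frac{c'\eta}J|\hat v\cdot\nabla\psi|\,\mathbf 1_{|v\cdot\nu|\ge1,\ \langle\psi\rangle\le2J}
-C\gamma-CH\,\mathbf 1_{|v\cdot\nu|\le1}. \tag{14}
$$

By Lemma 5, the condition $|v\cdot\nu|\le1$ confines $v$ to intervals of bounded length in two orthogonal directions. Splitting at $|v|=\lambda$ therefore gives

$$
\int_{|v\cdot\nu|\le1}f_\alpha\,dv\lesssim\lambda+\mathcal E/\lambda .
$$

With $\lambda=(1+\mathcal E)^{1/2}$, the last two terms of (14), integrated against $f_\alpha\,dv$, are $O(1+\mathcal E)$.

By the Vlasov equation, the integral of the left side of (14) against $f_\alpha\,dv\,dx\,dt$ equals $\big[\iint Wf_\alpha\big]_0^{t_*}=O(1)$. Together with (13), this proves the lemma. ∎

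## 6. A representation adapted to the symmetry

Let $u=\hat v-(\hat v\cdot e)e$ be the velocity transverse to the orbits. For a vector $w$ with $|w|<1$, put

$$
\theta=(1+u\cdot\omega)^{1/2},\qquad\phi=(1+w\cdot\omega)^{1/2}.
$$

Expanding squares gives

$$
\begin{aligned}
2\theta^2&=\gamma^{-2}+(\hat v\cdot e)^2+\beta^2+|u+\omega-(\omega\cdot e)e|^2,\\
2\phi^2&=1-|w|^2+|w+\omega|^2 .
\end{aligned}
$$

Consequently

$$
\gamma^{-1}+|\hat v\cdot e|+\beta+|u+\omega|+|\hat v+\omega|\lesssim\theta,\qquad|w+\omega|\lesssim\phi . \tag{15}
$$

By Lemma 5, on the support of $f_\alpha$ we also have

$$
\langle\psi\rangle\lesssim1+\gamma|\hat v\cdot e|\lesssim\gamma\theta . \tag{16}
$$

Inequality (16) is the reason for using $u$ in place of $\hat v$.

**Lemma 7.** *For $x\in Q$ and $|w|<1$,*

$$
|w\cdot E(t,x)|\lesssim1+\sum_\alpha\iint\Big(\frac{1+\phi/\theta}{R^2}+\frac{\phi+\beta}{R\gamma\theta^2}\big(H+|F^w_\alpha|\big)\Big)f_\alpha\,dv\,dy. \tag{17}
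$$

*Proof.* Differentiate the potentials in (9). This gives

$$
4\pi\,w\cdot E=-\sum q_\alpha\iint\Big(\frac{w\cdot(\omega+\hat v)}R\,\partial_sf_\alpha+\frac{w\cdot\omega}{R^2}f_\alpha\Big)dv\,dy+O(1). \tag{18}
$$

Here and below, boundary terms on $R=t$ involve only $f_\alpha(0)$ and are $O(t)$. Boundary terms on $R=\epsilon$ vanish as $\epsilon\to0$. The second term of (18) is already allowed in (17). We treat the first and drop $\alpha$.

Let $\lambda=\hat v\cdot Z/|Z|^2$, so that $\hat v=u+\lambda Z$. The function $\lambda f$ is invariant, and the phase-space field $(Z,Mv)$ is divergence-free. Hence $\operatorname{div}_y(\lambda fZ)=-\operatorname{div}_v(\lambda fMv)$. The Vlasov equation becomes

$$
\partial_sf+\operatorname{div}_y(uf)+\operatorname{div}_v(Gf)=0,\qquad G=F-\lambda Mv .
$$

With brackets denoting evaluation at $s=t-R$, this reads

$$
\theta^2[\partial_sf]=-\operatorname{div}_y[uf]-\operatorname{div}_v[Gf].
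$$

So the integral of the first term in the parentheses of (18) equals

$$
\iint(u\cdot\nabla_yk+G\cdot\nabla_vk)f\,dv\,dy+O(1),\qquad k=\frac{w\cdot(\omega+\hat v)}{R\theta^2}.
$$

Put $\xi=\hat v+\omega$, $\zeta=w+\omega$ and $b=(\hat v\cdot e)(\omega\cdot e)$. Then

$$
\theta^2=1+\hat v\cdot\omega-b,\qquad Rk=-1+\frac{\zeta\cdot\xi-b}{\theta^2},\qquad|\zeta\cdot\xi-b|\lesssim(\phi+\beta)\theta . \tag{19}
$$

*The derivative $\partial=u\cdot\nabla_y$.* We have $|\partial R|\le1$ and

$$
\partial\omega=\frac{u-(u\cdot\omega)\omega}R=O(\theta/R),\qquad
\partial e=\frac{Mu-(e\cdot Mu)e}{|Z|}=O(1).
$$

The vector $\partial e$ is orthogonal to $e$ and to $u$, hence to $\hat v$. Therefore

$$
\partial(\hat v\cdot e)=0,\qquad\partial(\omega\cdot e)=\partial\omega\cdot e+\xi\cdot\partial e=O(\theta/R).
$$

Also $\partial(\hat v\cdot\omega)=\xi\cdot\partial\omega=O(\theta^2/R)$. Thus $\partial b$ and $\partial(\theta^2)$ are $O(\theta^2/R)$, while $\partial(\zeta\cdot\xi)=O((\phi+\theta)\theta/R)$. By (19),

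$$
|u\cdot\nabla_yk|\lesssim(1+\phi/\theta)/R^2 .
$$

*The derivative $\partial=\partial_{v_i}$.* We have $|\partial\hat v|\le1/\gamma$ and $|\hat v\cdot\partial\hat v|\le\gamma^{-3}$. Hence

$$
\omega\cdot\partial\hat v=(\xi-\hat v)\cdot\partial\hat v=O(\theta/\gamma),\qquad\partial b=O(\beta/\gamma).
$$

Thus $\partial(\theta^2)=O(\theta/\gamma)$ and $\partial(\zeta\cdot\xi-b)=O((\phi+\beta)/\gamma)$. By (19),

$$
|\nabla_vk|\lesssim\frac{\phi+\beta}{R\gamma\theta^2}.
$$

Finally, $|\lambda Mv|\lesssim\gamma\theta$. This part of $G$ therefore contributes $O((1+\phi/\theta)/R)$, which is absorbed by the first kernel in (17). ∎

## 7. Integration along a trajectory

Fix a characteristic $(X(t),V(t))$ in the support of some species. From now on take $x=X(t)$ and $w=X'(t)=\hat V(t)$.

**Lemma 8.** *For invariant $h\ge0$ and all $\varrho,\Theta>0$,*

$$
\iint_{R\le\varrho,\ \beta\le\Theta}\phi^2\,h\,dy\,dt\lesssim\varrho\,\Theta\,\|h\|,\qquad
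\iint_{R\le\varrho}\beta\,h\,dy\,dt\lesssim\varrho\,\|h\| .
$$

*Proof.* For fixed $y$, the function $s=t-|y-X(t)|$ is strictly increasing in $t$, with derivative $\phi^2$. Hence

$$
\phi^2\,dy\,dt=d\sigma\,d\mu(z)\,ds,\qquad y=\mathfrak g_\sigma z .
$$

Fix $(s,z)$, discarding the null set where the orbit passes through $X(s)$. Let $\varrho'=\min(\varrho,t_*-s)$. The relevant values of $\sigma$ are those with $|\mathfrak g_\sigma z-X(s+\varrho')|\le\varrho'$. By (b) they form an interval $I$. On $I$ we have $t(\sigma)\in[s,s+\varrho]$, and differentiating $t-s=|y-X(t)|$ gives

$$
t'(\sigma)=\frac{\omega\cdot Z(y)}{\phi^2}.
$$

Since $h$ does not depend on $\sigma$, it suffices to prove

$$
|\{\sigma\in I:\beta\le\Theta\}|\lesssim\varrho\Theta,\qquad\int_I|t'|\,d\sigma\le2\varrho . \tag{20}
$$

Let $D(\sigma)=Z(y)\cdot(y-X(t))=R\,\omega\cdot Z(y)$. Then

$$
D'=MZ\cdot(y-X)+|Z|^2\Big(1-\frac{(w\cdot e)(\omega\cdot e)}{\phi^2}\Big).
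$$

The reflected vector $\omega-2(\omega\cdot e)e$ has length one, so

$$
\phi^2-2(w\cdot e)(\omega\cdot e)=1+w\cdot\big(\omega-2(\omega\cdot e)e\big)>0 .
$$

Together with (a), this gives $D'\ge|Z|^2/4\geq c^2/4$.

If $\beta\le\Theta$, then $|D|\lesssim\varrho\Theta$. This proves the first part of (20). The derivative $t'$ has the sign of $D$, so it changes sign at most once. This proves the second part. ∎

## 8. Proof of Theorem 1

Along the characteristic, $\frac d{dt}\gamma(V)=\kappa\,w\cdot E(t,X)$. We integrate (17) over $0\le t\le t_*$.

Fix a source species and drop $\alpha$. Split the integral into dyadic cells

$$
R\sim\varrho,\qquad\gamma\sim\Gamma,\qquad\theta\sim\Theta,\qquad\phi\sim\Phi,\qquad\langle\psi(y)\rangle\sim J .
$$

By (15), (16) and $1-|w|^2\ge P^{-2}$, a cell that meets the support satisfies

$$
\varrho\le1,\qquad1\le\Gamma\le P,\qquad P^{-1}\lesssim\Theta,\Phi\lesssim1,\qquad1\le J\lesssim\Gamma\Theta . \tag{21}
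$$

For each $\varrho$ there are $O(\log^4P)$ such cells. Put $\Lambda=\max(\Theta,\Phi)$.

### Bounds on one cell

The pair $(t,y)$ lies in the set

$$
\mathcal C=\{R\sim\varrho,\ R\le t,\ \phi\sim\Phi,\ \beta\le C\Theta\}.
$$

For fixed $t$, the direction $\omega$ lies in a set of diameter $O(\Phi)$. By (7), it also lies in the band $|\omega\cdot Z(X(t))|\lesssim\Theta$. Thus

$$
|\mathcal C|\lesssim\varrho^3\Phi\min(\Phi,\Theta)=\varrho^3\Phi^2\Theta/\Lambda . \tag{22}
$$

For invariant $h\ge0$, Lemma 8 gives

$$
\int_{\mathcal C}h\lesssim\frac{\varrho\Theta}{\Phi^2}\|h\|,\qquad
\int_{\mathcal C}(\phi+\beta)h\lesssim\frac{\varrho\Theta}\Lambda\|h\| . \tag{23}
$$

The first bound is immediate, and it implies the second when $\Phi\ge\Theta$. When $\Phi<\Theta$, use the first estimate of Lemma 8, with $\Phi$ in place of $\Theta$, on $\{\beta\le\Phi\}$. Use its second estimate on $\{\beta>\Phi\}$.

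Let $n(t,y)=\int_{\gamma\sim\Gamma,\ \theta\sim\Theta}f\,dv$. Lemma 5 with (10), and the definition of $\mathcal E$, give

$$
n\lesssim\Gamma^2\Theta,\qquad n\lesssim\mathcal E/\Gamma . \tag{24}
$$

Let $I_1,I_2,I_3$ be the contributions of the cell to the three terms of (17): the $R^{-2}$ term, the $H$ term and the $F^w$ term.

### The $R^{-2}$ term

We have $I_1\lesssim\Lambda\Theta^{-1}\varrho^{-2}\int_{\mathcal C}n$. Use either $n\lesssim\mathcal E/\Gamma$ with (23), or $n\lesssim\Gamma^2\Theta$ with (22). This gives

$$
I_1\lesssim\min\Big(\frac\Lambda{\varrho\Gamma\Phi^2},\ \varrho\Gamma^2\Phi^2\Theta\Big)\lesssim\min(P^{1/2},\varrho P^2).
$$

The bound $P^{1/2}$ comes from the geometric mean.

### The $H$ term

We have $I_2\lesssim(\varrho\Gamma\Theta^2)^{-1}\int_{\mathcal C}(\phi+\beta)Hn$. By (24), $Hn\lesssim(\Gamma\Theta)^{1/2}(1+\mathcal E)$. So (23) and (21) give

$$
I_2\lesssim(\Gamma\Theta)^{-1/2}\Lambda^{-1}\lesssim\Lambda^{-1}.
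$$

Alternatively, use $n\lesssim\Gamma^2\Theta$ and the Cauchy–Schwarz inequality with weight $\phi+\beta\lesssim\Lambda$:

$$
I_2\lesssim\frac{\Gamma}{\varrho\Theta}\Big(\frac{\varrho\Theta}\Lambda\Big)^{1/2}\big(\Lambda|\mathcal C|\big)^{1/2}\lesssim\varrho\Gamma\Lambda^{1/2}.
$$

Since $\min(\Lambda^{-1},\Gamma\Lambda^{1/2})\le\Gamma^{2/3}$, we obtain $I_2\lesssim\min(P^{2/3},\varrho P)$.

### The wall term under (H1)

Apply (23) to the invariant function in Lemma 6. By (21),

$$
I_3\lesssim\frac1{\varrho\Gamma\Theta^2}\cdot\frac{\varrho\Theta}\Lambda\cdot J\lesssim\Lambda^{-1}.
$$

For a second bound, we claim that

$$
\int_{\mathcal C\cap\{y\in\Omega\}}|\nabla\psi|\,\mathbf 1_{\langle\psi\rangle\le2J}\lesssim J\varrho^2\Theta . \tag{25}
$$

Fix $t$. The points $y$ satisfy $|y-x|\le\min(2\varrho,\tau)$ and $|Z(x)\cdot(y-x)|\lesssim\varrho\Theta$.

If $\operatorname{dist}(x,\partial\Omega)>2\tau$, then $\nabla\psi=O(1)$ on this set, whose volume is $O(\varrho^3\Theta)$. Otherwise, integrate along the lines in (c). By monotonicity each line contributes $O(J)$. Since $\nu_x\perp Z(x)$, the lines that meet the set have cross-sectional area $O(\varrho^2\Theta)$. This proves (25).

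Now $|F^w|\lesssim|\nabla\psi|$ and $J\lesssim\Gamma\Lambda$. So (24) and (25) give

$$
I_3\lesssim\frac\Lambda{\varrho\Gamma\Theta^2}\cdot\Gamma^2\Theta\cdot J\varrho^2\Theta=\varrho\Gamma\Lambda J\lesssim\varrho\Gamma^2\Lambda^2 .
$$

Since $\min(\Lambda^{-1},\Gamma^2\Lambda^2)\le\Gamma^{2/3}$, we obtain $I_3\lesssim\min(P^{2/3},\varrho P^2)$.

### The wall term under (H2)

We may assume $2\le a<3$. In the cell, $|F^w|\lesssim J^a\lesssim(\Gamma\Theta)^a$. Using $n\lesssim\mathcal E/\Gamma$ and (23), we get

$$
I_3\lesssim(\Gamma\Theta)^{a-2}\lesssim P^{a-2}.
$$

Using $n\lesssim\Gamma^2\Theta$ and (22), we get $I_3\lesssim\varrho P^4$.

### Conclusion

Put $p=2/3$ under (H1), and $p=\max(2/3,a-2)$ under (H2). In both cases $p<1$, and each cell contributes $O(\min(P^p,\varrho P^4))$. Summing over the cells and over dyadic $\varrho\le1$ gives

$$
\int_0^{t_*}|\hat V\cdot E(t,X)|\,dt\lesssim P^p\log^5P .
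$$

This holds for every characteristic in the supports. Hence $P\lesssim1+P^p\log^5P$, so $P$ is bounded independently of $t_*<\tau$. By Lemma 5, $|\psi|$ is also bounded on the supports. This contradicts Proposition 4, so $T=\infty$. Uniqueness was proved in Section 2. ∎

## 9. Necessity and the conducting vessel

### Proof of Theorem 2

Suppose (C) fails at $x_0\in\partial\Omega$. The monotone profile $\Psi$ at $x_0$ then has a finite limit at $0$, so $\Psi'$ is integrable near $0$.

Let $\mathbf n=-\nabla d(x_0)/|\nabla d(x_0)|$. Choose $\delta,c>0$ such that $U_0=\{|x-x_0|\le2\delta\}$ lies in $U$ and

$$
w\cdot\nabla d\le-c\quad\text{on }U_0\quad\text{whenever }|w-\mathbf n|\le\tfrac12 .
$$

Let $D_0$ be a closed ball in $\Omega\cap\{|x-x_0|<\delta\}$ on which $d<c\delta$. For a large number $\lambda$, put $\Sigma=D_0\times\{|v-\lambda\mathbf n|\le1\}$.

Choose a smooth invariant admissible function $g\ge0$ that is positive on $\Sigma$ and supported in some $\{r\le L\}$. Take $f_1^0=\epsilon g$, let the other species vanish, and put $B^0=0$. Let $E^0$ be the Coulomb field. Its defining integral converges because the charge density is bounded and supported in a ball or a tube. The field $E^0$ is smooth and invariant. The initial energy in any fixed ball is $O(\epsilon)$.

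Suppose an admissible solution exists on $[0,\delta]$. Characteristics starting in $\Sigma$ then stay in $\Omega\cap U_0$. By Liouville's theorem and (2),

$$
\int_\Sigma\int_0^\delta(|E|+|B|)(t,X)\,\mathbf 1_{|V|\le2\lambda}\,dt\,dx\,dv
\le C\lambda^3\int_0^\delta\!\!\int_{U_0}(|E|+|B|)\le C_{\lambda,g}\,\epsilon^{1/2}.
$$

For small $\epsilon$, the time integral on the left is therefore at most $1$ for some characteristic. We follow that characteristic.

As long as $|V-\lambda\mathbf n|\le\lambda/8$, we have $|V|\le2\lambda$ and $|\hat V-\mathbf n|\le1/2$. Then $d(X)$ decreases at rate at least $c$. During this time

$$
\int|B_{\rm ext}(X)|\,dt\le C\int_0^{c\delta}|\Psi'|+C=:C_0,
$$

where $C_0$ is independent of $\lambda$ and $\epsilon$. It follows that $|V-\lambda\mathbf n|\le1+|\kappa_1|(1+C_0)$.

Choose $\lambda$ so large that this is less than $\lambda/8$, and then choose $g$ and $\epsilon$. By continuity, the condition $|V-\lambda\mathbf n|\le\lambda/8$ holds on all of $[0,\delta]$. Thus $d(X(\delta))<0$, which contradicts $X(\delta)\in\Omega$. ∎

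### Proof of Corollary 3

Let $4\delta=\operatorname{dist}(\Omega,\partial\mathcal U)$. Take a smooth invariant cutoff $\chi$ that equals $1$ within distance $\delta$ of $\Omega$ and vanishes beyond distance $2\delta$.

Theorem 1 does not require Gauss's laws, so it applies to the data $(f^0_\alpha,\chi E^0,\chi B^0)$. For $t\le\delta$, the resulting fields vanish beyond distance $3\delta$ from $\Omega$.

Next solve the linear source-free Maxwell problem in $\mathcal U$, with the perfect conductor condition and the compatible data $(1-\chi)(E^0,B^0)$. Its solution is smooth and invariant. By finite speed of propagation it vanishes on $\Omega$ for $t\le\delta$.

The sum of the two solutions solves the problem on $[0,\delta]$. At time $\delta$ it again satisfies the hypotheses of the corollary. Since $\delta$ is fixed, iteration gives a global solution. Uniqueness follows from the $L^2$ estimate of Section 2 on $\mathcal U$, where the boundary flux vanishes. ∎
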